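\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bh}{\mathbb{H}}
\newcommand{\bt}{{\boldsymbol\theta}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
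\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Holonomy rigidity of hyperbolic cone surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we decide when a marked hyperbolic surface with given cone angles less than $2\pi$ is determined by its holonomy. This happens exactly when no non-peripheral simple closed curve has elliptic holonomy, and otherwise infinitely many marked surfaces share the holonomy. It follows that the holonomy map is injective precisely when any two cone angles have sum at most $2\pi$. We also find the largest domain of discontinuity of the mapping class group in the corresponding component of the relative character variety.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with punctures $p_1,\dots,p_n$, $n\geq1$. Define the Teichm\"uller space of cone metrics
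\[
\cT(\bt)=\big\{\text{hyperbolic metrics on $S$ with cone angle $\theta_j$ at $p_j$}\big\}/\text{isotopy}
\]
for angles $\bt=(\theta_1,\dots,\theta_n)\in(0,2\pi)^n$ for which the Gauss--Bonnet area
\begin{equation}\label{area}
v(S)=2\pi(2g-2+n)-\sum_{j=1}^n\theta_j
\end{equation}
is positive. These assumptions on $\bt$ are in force throughout. Each conformal class contains exactly one such metric \cite{McO,Tro}, and this identifies $\cT(\bt)$ homeomorphically with the Teichm\"uller space $\cT$ of $n$-pointed genus $g$ Riemann surfaces, see \cite{MWe,MonPoi}. In particular the pure mapping class group $\Mod$ acts properly on $\cT(\bt)$.

The holonomy $\rho:\pi_1(S)\to\PSL(2,\br)$ of a cone metric sends a positively oriented loop $c_j$ around $p_j$ to a rotation through $\theta_j$. Its volume, or Toledo invariant, which is recalled in Section~\ref{sec:max}, is the area \eqref{area}. Hence holonomy defines a $\Mod$-equivariant map
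\[
\hol:\cT(\bt)\to\cX(\bt)=\big\{\rho\mid \rho(c_j)\text{ is a rotation through }\theta_j,\ \Vol(\rho)=v(S)\big\}/\PSL(2,\br).
\]
The target is the component of maximal volume of the relative character variety, and Mondello \cite{MonTop} proved that it is a cell of dimension $6g-6+2n$. The map $\hol$ is a local homeomorphism \cite{Luo,MonPoi}. Indeed, the edge lengths of a geodesic triangulation with vertices at the cone points are local coordinates on $\cT(\bt)$, subject to the angle conditions, and they are distances between fixed points of elements of the holonomy group.

A closed hyperbolic surface is recovered from its holonomy as a quotient of the hyperbolic plane $\bh$, and by Goldman's theorem \cite{GolTop} these holonomies fill out a component of the character variety. The holonomy of a cone metric usually has dense image, so no quotient is available. This raises the question of whether a cone metric is determined by its holonomy. An affirmative answer is known in two situations:
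\begin{enumerate}[label=(\Roman*)]
\item \label{small} when all $\theta_j\leq\pi$, Mondello \cite{MonPoi} proved that $\hol$ is injective by rebuilding the surface from a geodesic pants decomposition; and
\item when $(g,n)=(1,1)$, Goldman \cite{GolMod} used trace coordinates to prove that $\hol$ is a homeomorphism for every angle in $(0,2\pi)$.
\end{enumerate}
Once an angle exceeds $\pi$, a simple closed curve may have no smooth geodesic representative. Its holonomy then no longer records a length on the surface, and the method of \ref{small} breaks down.

The answer for general angles is given by the following theorem. By a {\em curve} we always mean the isotopy class of a simple closed curve in $S$ that bounds neither a disk nor a once-punctured disk. The identity is not counted as elliptic.

\begin{theorem}\label{rigid}
Let $X\in\cT(\bt)$ have holonomy $\rho$. If no curve has elliptic holonomy then $X$ is the only point of $\cT(\bt)$ with holonomy $\rho$. If some curve has elliptic holonomy then infinitely many points of $\cT(\bt)$ have holonomy $\rho$.
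\end{theorem}

Only one type of curve needs to be tested. Call a curve {\em light} if it bounds a disk containing exactly two punctures $p_j,p_k$, and $\theta_j+\theta_k>2\pi$. We show in Proposition~\ref{full} that if some curve is elliptic then some light curve is elliptic. A light curve $\gamma$ encircles an embedded arc from $p_j$ to $p_k$. If the developed endpoints of the arc are a distance $D$ apart then
\begin{equation}\label{trace}
|\tr\rho(\gamma)|=2\left|\cos\tfrac{\theta_j}{2}\cos\tfrac{\theta_k}{2}-\sin\tfrac{\theta_j}{2}\sin\tfrac{\theta_k}{2}\cosh D\right|.
\end{equation}
Thus $X$ is determined by its holonomy if and only if every such arc satisfies
\[
\cosh D\geq\frac{1+\cos(\theta_j/2)\cos(\theta_k/2)}{\sin(\theta_j/2)\sin(\theta_k/2)}.
\]
In positive genus both alternatives of Theorem~\ref{rigid} occur as soon as there is a light curve, see Appendix~\ref{examples}.

The second part of Theorem~\ref{rigid} is a short application of the recurrence of Dehn twists along elliptic curves, a mechanism used by Goldman in \cite{GolMod}. The substance of the theorem is the first part, which we prove in a form that does not assume that $\rho$ is a holonomy. Let $\cN(\bt)\subset\cX(\bt)$ be the closed invariant subset of representations that send no curve to an elliptic element.

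\begin{theorem}\label{unique}
Every $\rho\in\cN(\bt)$ is the holonomy of exactly one point of $\cT(\bt)$.
\end{theorem}

The proof of Theorem~\ref{unique} uses the energy $E_\rho:\cT\to\br$ of equivariant harmonic maps, whose critical points are exactly the cone metrics with holonomy $\rho$. Energy functions on Teichm\"uller space are studied in \cite{GWe,Trb}, and Labourie \cite{Lab} used them to prove uniqueness of equivariant minimal surfaces. The usual arguments depend on properness of the energy, which is deduced from discreteness of the representation. We do not prove properness. Instead we show that inside a sufficiently large thick part of $\cT$ the energy can always be decreased without leaving the thick part, and we use compactness modulo the diagonal action of $\Mod$ on $\cX(\bt)\times\cT$. The main step is an estimate for a harmonic map that reverses orientation across a long collar.

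When there are no light curves we obtain the following sharp statement.

\begin{corollary}\label{chamber}
The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\theta_j+\theta_k\leq2\pi$ for all $j\neq k$;
\item $\hol$ is injective;
\item $\hol:\cT(\bt)\to\cX(\bt)$ is a homeomorphism;
\item $\Mod$ acts properly on $\cX(\bt)$.
\end{enumerate}
\end{corollary}

Condition (i) is empty when $n=1$. So in every genus a surface with a single cone point of angle less than $2\pi$ is determined by its holonomy. For the remaining angles, the next corollary locates the part of $\cX(\bt)$ on which the action is proper.

\begin{corollary}\label{domain}
The group $\Mod$ acts properly on $\cN(\bt)$. The interior of $\cN(\bt)$ is the largest invariant open subset of $\cX(\bt)$ on which $\Mod$ acts properly.
\end{corollary}

Related domains of discontinuity appear in work of Nair \cite{Nai}, who proved that the holonomies of a class of cone surfaces are simple-stable. The existence of cone or branched metrics with prescribed holonomy is studied by Mathews \cite{Mat} and by Deroin and Tholozan \cite{DThHol}. Our main concern is uniqueness, and existence in Theorem~\ref{unique} comes out of the same argument.

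The strict form of the inequality in Corollary~\ref{chamber}(i) occurs in work of Anagnostou and Norbury \cite{ANo}. They show that it prevents cone points from colliding, and that under it the Weil--Petersson volume of $\cT(\bt)/\Mod$ is the value $V_{g,n}(i\theta_1,\dots,i\theta_n)$ of Mirzakhani's polynomial. Goldman's symplectic form, suitably normalised, pulls back under $\hol$ to the Weil--Petersson form \cite{MonPoi}. Hence Corollary~\ref{chamber} transfers their formula to the character variety.

\begin{corollary}
If $\theta_j+\theta_k<2\pi$ for all $j\neq k$, then $\cX(\bt)/\Mod$ is an orbifold with symplectic volume $V_{g,n}(i\theta_1,\dots,i\theta_n)$.
\end{corollary}

In Section~\ref{sec:max} we characterise $\cN(\bt)$ by the volumes of subsurfaces and prove the second part of Theorem~\ref{rigid}. Theorem~\ref{unique} and the corollaries are proven in Section~\ref{sec:energy}, with the collar estimate postponed to Section~\ref{sec:collar}. Appendix~\ref{harmonic} adapts the standard properties of the energy to elliptic boundary holonomy, and Appendix~\ref{examples} contains the examples.

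\section{Maximal representations}\label{sec:max}

In this section we study how the volume of a representation in $\cX(\bt)$ is shared among subsurfaces. This gives a description of $\cN(\bt)$ that survives both restriction to subsurfaces and passage to limits.

\subsection{Volumes of subsurfaces}

Following \cite{DThSup}, define $\vartheta:\PSL(2,\br)\to[0,2\pi]$ to be the rotation angle on elliptic elements, $0$ on hyperbolic and positive parabolic elements, and $2\pi$ on negative parabolic elements and the identity. The inverse of a positive parabolic element is negative. Hence
\begin{equation}\label{hyp}
\vartheta(A)=\vartheta(A^{-1})=0\quad\Leftrightarrow\quad A\text{ is hyperbolic}.
\end{equation}

Let $F$ be a connected oriented punctured surface with $\chi(F)<0$. A representation $\sigma:\pi_1(F)\to\PSL(2,\br)$ has a volume $\Vol(\sigma)\in\br$. It is the integral over $F$ of the pullback of the area form of $\bh$ by an equivariant map that is modelled on a cone, a cusp or a geodesic boundary at each end. At an end with elliptic holonomy one may equally take the map to be constant. In particular, the volume of the holonomy of a hyperbolic metric with cusps, cone points and branch points is its area.

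We use the following results of Burger, Iozzi and Wienhard \cite{BIW} and of Deroin and Tholozan \cite[Theorem 1]{DThSup}. The volume is continuous in $\sigma$, and it is additive when $F$ is cut along curves. If $\vartheta(\partial F)$ denotes the sum of the values of $\vartheta\circ\sigma$ on the positively oriented loops around the ends of $F$, then
\begin{equation}\label{MW}
\Vol(\sigma)+\vartheta(\partial F)\in2\pi\bz,\qquad
\Vol(\sigma)\leq\max\big\{2\pi|\chi(F)|-\vartheta(\partial F),\,0\big\}.
\end{equation}

A {\em subsurface} $F\subset S$ is a component of the complement of a possibly empty set of disjoint, distinct curves. Each end of $F$ is either a puncture $p_j$ or a {\em boundary curve}. Put
\[
v(F)=2\pi|\chi(F)|-\sum_{p_j\in F}\theta_j ,
\]
which is additive under cutting. A pair of pants $P\subset S$ satisfies $v(P)>-2\pi$, and $v(P)>0$ unless $P$ contains exactly two punctures and their angles have sum at least $2\pi$. The light curves are those that bound a pair of pants with $v(P)<0$. All representations of subsurfaces below send $c_j$ to a rotation through $\theta_j$.

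\begin{definition}
A representation $\sigma$ of a subsurface $F$ is {\em full} if $\Vol(\sigma|_P)=v(P)$ for each pair of pants $P$ in each pants decomposition of $F$.
\end{definition}

Fullness is a closed condition. It is preserved by restriction to subsurfaces and by $\Mod$.

\begin{lemma}\label{fullhyp}
Let $\sigma$ be a full representation of a subsurface $F$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $v(F)>0$ then $\vartheta\circ\sigma$ vanishes on each positively oriented boundary curve of $F$.
\item Every non-peripheral curve $\gamma\subset F$ has hyperbolic or parabolic image, and the image is hyperbolic if $\gamma$ is not light.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s\geq0$ be the sum of $\vartheta\circ\sigma$ over the boundary curves. Additivity and \eqref{MW} give $v(F)=\Vol(\sigma)\leq\max\{v(F)-s,0\}$. When $v(F)>0$ this forces $s=0$, which is (a).

For (b), extend $\gamma$ to a pants decomposition of $F$. Let $P$ and $P'$ be the possibly equal pairs of pants on the two sides of $\gamma$, with $v(P)\geq v(P')$. Then $v(P)>0$, since otherwise each of $P,P'$ contains two punctures and $v(S)=v(P)+v(P')\leq0$. By (a) applied to $P$, the element $\sigma(\gamma)$ is hyperbolic or parabolic.

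If $v(P')>0$ then (a) applies on both sides, and $\sigma(\gamma)$ is hyperbolic by \eqref{hyp}. If $v(P')=0$ then $\sigma(\gamma)$ is a product of two rotations with angle sum $2\pi$. By \eqref{trace} such a product is the identity when the centres agree and hyperbolic otherwise, so again $\sigma(\gamma)$ is hyperbolic. In the remaining case $\gamma$ is light.
\end{proof}

\begin{proposition}\label{full}
For $\rho\in\cX(\bt)$ the following are equivalent: \textup{(i)} $\rho\in\cN(\bt)$; \textup{(ii)} no light curve has elliptic image; \textup{(iii)} $\rho$ is full.
\end{proposition}

\begin{proof}
Clearly (i) implies (ii), and (iii) implies (i) by Lemma~\ref{fullhyp}. Assume (ii) and fix a pants decomposition of $S$. We claim that $\Vol(\rho|_P)\leq v(P)$ for each of its pairs of pants. When $v(P)\geq0$ this is immediate from \eqref{MW}. When $v(P)<0$, the boundary curve of $P$ is light, hence not elliptic. Then \eqref{MW} gives $\Vol(\rho|_P)\in v(P)+2\pi\bz$ and $\Vol(\rho|_P)\leq0<v(P)+2\pi$, which proves the claim. Summed over the decomposition, both sides of the claimed inequality give $v(S)$, so equality holds for each $P$.
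\end{proof}

\subsection{Twisting along elliptic curves}

The following proposition contains the second part of Theorem~\ref{rigid}.

\begin{proposition}\label{recur}
If $\rho\in\cX(\bt)\setminus\cN(\bt)$ then there are distinct $\varphi_k\in\Mod$ with $\varphi_k\rho\to\rho$. Moreover $\hol^{-1}(\rho)$ is empty or infinite.
\end{proposition}

\begin{proof}
Let $\rho(\gamma)$ be elliptic. Choose integers $0<m_1<m_2<\cdots$ with $\rho(\gamma)^{m_k}\to1$, and let $\varphi_k$ be the $m_k$th power of the Dehn twist along $\gamma$. If $\gamma$ separates, $\varphi_k\rho$ is obtained from $\rho$ by conjugating its restriction to one side by $\rho(\gamma)^{\pm m_k}$. Otherwise it is obtained by multiplying the image of the stable letter of the HNN extension by $\rho(\gamma)^{\pm m_k}$. In both cases $\varphi_k\rho\to\rho$.

Suppose that $\rho=\hol(X)$. Since $\hol$ is a local homeomorphism, for large $k$ there are $X_k\to X$ with $\hol(X_k)=\varphi_k\rho$. The points $\varphi_k^{-1}X_k$ all have holonomy $\rho$. They leave every compact set because $\Mod$ acts properly on $\cT$.
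\end{proof}

\section{Energy on Teichm\"uller space}\label{sec:energy}

In this section we prove Theorem~\ref{unique} by deforming sublevel sets of the energy. From now on a point $X\in\cT$ is regarded as a conformal structure. The length $\ell_\gamma(X)$ of a curve always refers to the {\em complete} hyperbolic metric in the class $X$, with cusps at the punctures, whereas $\hol(X)$ refers to the cone metric. We use the collar lemma freely \cite{Bus}. In particular, curves of length at most $1$ are disjoint, so there are at most $3g-3+n$ of them and their differentials $d\ell_\gamma$ are linearly independent.

Let $f$ be an equivariant map from the universal cover of $S$ to the upper half-plane. In a local conformal coordinate $w=t+i\phi$ write
\begin{equation}\label{ab}
a=\frac{\partial_wf}{\im f},\qquad b=\frac{\partial_w\bar f}{\im f}.
\end{equation}
The energy density of $f$ is $|a|^2+|b|^2$, its Jacobian is $|a|^2-|b|^2$, and its Hopf differential is $q=ab\,dw^2$. The quantities $|a|$, $|b|$ and $q$ are unchanged when $f$ is composed with an element of $\PSL(2,\br)$. For $\rho\in\cX(\bt)$ define
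\[
E_\rho(X)=\inf_f\int_S(|a|^2+|b|^2)\,dt\,d\phi ,
\]
where $f$ ranges over locally Lipschitz $\rho$-equivariant maps. The next three statements are proven in Appendix~\ref{harmonic}.

\begin{proposition}\label{energy}
For $(\rho,X)\in\cX(\bt)\times\cT$ the infimum is attained by a unique map. This map is harmonic, and its Hopf differential $q$ is holomorphic with $2\int|q|\leq E_\rho(X)$. Furthermore:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E_\rho$ is of class $C^1$, with $dE_\rho(\mu)=-4\re\int q\mu$ on Beltrami differentials $\mu$, and both $E_\rho(X)$ and $dE_\rho(X)$ are continuous in $(\rho,X)$;
\item $E_\rho\geq v(S)$, and $\ E_\rho(X)=v(S)\ \Leftrightarrow\ dE_\rho(X)=0\ \Leftrightarrow\ \hol(X)=\rho$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{limit}
Let $(\rho_k,X_k)$ be a sequence with $E_{\rho_k}(X_k)$ bounded, and let $f_k$ be the minimising maps. After applying elements of $\Mod$ and passing to a subsequence, there is a possibly empty set $\Gamma$ of disjoint curves, with lengths tending to zero, such that on each component $F$ of $S\setminus\Gamma$:
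\begin{enumerate}[label=\textup{(\alph*)}]
\item the complete metrics converge smoothly on compact sets to a complete metric of finite area;
\item after composing with isometries of $\bh$, which depend on $k$ and $F$, the restrictions of $\rho_k$ converge to a representation $\sigma_F$, and the $f_k$ converge smoothly on compact sets to a $\sigma_F$-equivariant harmonic map $f_F$.
\end{enumerate}
In particular, for any $E_0$ and $\epsilon>0$, the set of pairs $(\rho,X)$ with $E_\rho(X)\leq E_0$ and $\ell_\gamma(X)\geq\epsilon$ for all curves $\gamma$ is compact modulo $\Mod$.
\end{lemma}

\begin{lemma}\label{conformal}
Let $F$ be a subsurface with a conformal structure in which all ends are punctures, and let $\sigma$ send the boundary curves of $F$ to parabolic elements. Let $f$ be a non-constant $\sigma$-equivariant harmonic map with vanishing Hopf differential.
\begin{enumerate}[label=\textup{(\alph*)}]
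\item Either $\Vol(\sigma)>0$ and $f$ is holomorphic, or $\Vol(\sigma)<0$ and $f$ is antiholomorphic.
\item Write the end at a boundary curve as a flat cylinder $\{t>0\}\times\br/2\pi\bz$. Then $|df|>0$ for large $t$, and $|df|$ and $\partial_t\log|df|$ tend to zero uniformly as $t\to\infty$.
\item If $F=S$ and $\Vol(\sigma)=v(S)$, then $f$ is the developing map of a metric in $\cT(\bt)$.
\end{enumerate}
\end{lemma}

\subsection{Sublevel sets}

Theorem~\ref{unique} follows from three propositions. The first shows that on a connected set of bounded energy only light curves can become arbitrarily short.

\begin{proposition}\label{heavy}
Let $\rho\in\cN(\bt)$ and let $W$ be a connected component of $\{E_\rho<E_0\}$. There is a positive lower bound for $\ell_\gamma(X)$ over all $X\in W$ and all curves $\gamma$ that are not light.
\end{proposition}

\begin{proof}
Write $L_\rho(\gamma)$ for the translation length of $\rho(\gamma)$. If $\ell_\gamma(X)\leq1$, the collar of $\gamma$ is conformal to a flat cylinder of circumference $2\pi$ whose height is at least a constant multiple of $1/\ell_\gamma(X)$. Each circle of the cylinder is sent to a path of length at least $L_\rho(\gamma)$. The Cauchy--Schwarz inequality then gives a universal constant $C_0$ with
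\begin{equation}\label{translation}
L_\rho(\gamma)^2\leq C_0\,E_\rho(X)\,\ell_\gamma(X)\qquad\text{whenever }\ell_\gamma(X)\leq1.
\end{equation}

We claim that there is $\delta>0$ such that, for $\gamma$ not light,
\begin{equation}\label{barrier}
E_\rho(X)\leq E_0,\quad\ell_\gamma(X)=1\quad\Rightarrow\quad L_\rho(\gamma)\geq\delta.
\end{equation}
Otherwise there are such pairs $(X_k,\gamma_k)$ with $L_\rho(\gamma_k)\to0$. Apply Lemma~\ref{limit} to $(\rho,X_k)$. The translates of the $\gamma_k$ have length $1$, so eventually they neither belong to nor cross $\Gamma$. Along a subsequence they are therefore equal to a fixed non-peripheral curve $\gamma$ in a component $F$, and $\gamma$ is not light. The representation $\sigma_F$ is a limit of full representations by Proposition~\ref{full}. Hence $\sigma_F(\gamma)$ is hyperbolic by Lemma~\ref{fullhyp}. But its translation length is $\lim L_\rho(\gamma_k)=0$. This proves \eqref{barrier}.

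Choose $0<\epsilon_0<1$ with $C_0E_0\epsilon_0<\delta^2$. Suppose that $\gamma$ is not light and that $\ell_\gamma<\epsilon_0$ at some point of $W$. Then $L_\rho(\gamma)<\delta$ by \eqref{translation}, so by \eqref{barrier} the function $\ell_\gamma$ omits the value $1$ on $W$. As $W$ is connected, $\ell_\gamma<1$ on all of $W$. Thus there are at most $3g-3+n$ such curves. Each has $L_\rho(\gamma)>0$ by Lemma~\ref{fullhyp}, and \eqref{translation} bounds its length on $W$ below by $L_\rho(\gamma)^2/(C_0E_0)$.
\end{proof}

This argument does not apply to a light curve, which may have parabolic holonomy. The next proposition shows instead that it is never necessary to shorten a short light curve in order to decrease the energy. Its proof occupies Section~\ref{sec:collar}.

\begin{proposition}\label{light}
For each $E_0$ there is $\epsilon_1\in(0,1)$ with the following property. Suppose that $\rho\in\cN(\bt)$, that $E_\rho(X)\leq E_0$, and that at $X$
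\begin{equation}\label{KKT}
dE_\rho=\sum_\beta\lambda_\beta\,d\ell_\beta,\qquad\lambda_\beta\geq0,
\end{equation}
where the sum is over light curves with $\ell_\beta(X)\leq\epsilon_1$. Then all $\lambda_\beta$ vanish.
\end{proposition}

\begin{proposition}\label{push}
Let $\rho\in\cN(\bt)$ and let $\alpha:[0,1]\to\cT$ be a path. There is $\epsilon>0$ such that for every $E_1>v(S)$ there is a path $\alpha'$ along which $E_\rho\leq E_1$ and all curves have length at least $\epsilon$, and which satisfies $\alpha'(s)=\alpha(s)$ whenever $E_\rho(\alpha(s))=v(S)$.
\end{proposition}

\begin{proof}
Choose $E_0>\max_\alpha E_\rho$ and let $W$ be the component of $\{E_\rho<E_0\}$ containing $\alpha$. By Proposition~\ref{heavy} we can choose $0<\epsilon\leq\epsilon_1$ so that curves that are not light have length at least $2\epsilon$ on $W$, and so that $\alpha$ lies in
\[
K=\{X\in W\mid\ell_\gamma(X)\geq\epsilon\text{ for all curves }\gamma\}.
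\]
We may assume $E_1<E_0$. Let $Z\subset\cN(\bt)\times\cT$ consist of the pairs $(\sigma,X)$ for which $E_1\leq E_\sigma(X)\leq E_0$, light curves have length at least $\epsilon$, and all other curves have length at least $2\epsilon$. This set is closed and invariant, hence compact modulo $\Mod$ by Lemma~\ref{limit}.

At each $(\sigma,X)\in Z$ there is a tangent vector $\xi\in T_X\cT$, of unit Weil--Petersson norm, with
\begin{equation}\label{descent}
dE_\sigma(\xi)<0,\qquad d\ell_\beta(\xi)>0\ \text{ for all $\beta$ with }\ell_\beta(X)=\epsilon.
\end{equation}
If not, separation of convex cones gives $\lambda_0\,dE_\sigma=\sum\lambda_\beta\,d\ell_\beta$ with non-negative coefficients, not all zero, where the $\beta$ have length $\epsilon$ and hence are light. Independence of the $d\ell_\beta$ shows that $\lambda_0>0$. Proposition~\ref{light} then gives $dE_\sigma=0$, which contradicts $E_\sigma(X)>v(S)$.

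A vector satisfying \eqref{descent} extends to a field satisfying \eqref{descent} at all nearby pairs, by Proposition~\ref{energy}(a). By compactness modulo $\Mod$, there is therefore $\eta>0$ such that $\xi$ can be chosen with $dE_\sigma(\xi)<-\eta$ at every point of $Z$.

Now take $\sigma=\rho$. The set $K_1=K\cap\{E_\rho\geq E_1\}$ is closed in $W$, and $\{\rho\}\times K_1\subset Z$. Cover $K_1$ by open subsets of $W\cap\{E_\rho>v(S)\}$ carrying smooth unit fields as above, and use the zero field on $W\setminus K_1$. A partition of unity gives a smooth vector field $V$ on $W$, of norm at most $1$, such that:
\begin{itemize}
\item $dE_\rho(V)\leq0$ on $W$, and $dE_\rho(V)\leq-\eta$ on $K_1$;
\item $V=0$ wherever $E_\rho=v(S)$;
\item at each point of $K$, either $V=0$ or $d\ell_\beta(V)>0$ for all $\beta$ of length $\epsilon$.
\end{itemize}
The forward flow of $V$ preserves $K\cap\{E_\rho\leq\max_\alpha E_\rho\}$. This is a closed subset of the $\epsilon$-thick part of $\cT$. The thick part is compact modulo $\Mod$ \cite{Mum}, so paths of finite length in it converge, and the flow exists for all positive times. Let $\alpha'$ be the image of $\alpha$ after time $(E_0-E_1)/\eta$.
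\end{proof}

\begin{proof}[Proof of Theorem~\ref{unique}]
Apply Proposition~\ref{push} to a constant path and let $E_1\to v(S)$. This gives points $X_k$ in a fixed thick part with $E_\rho(X_k)\to v(S)$. By Lemma~\ref{limit}, along a subsequence there are $\varphi_k\in\Mod$ with $(\varphi_k\rho,\varphi_kX_k)\to(\sigma,X)$. By Proposition~\ref{energy} we have $E_\sigma(X)=v(S)$, so $\sigma=\hol(X)$. The image of $\hol$ is open, hence contains $\varphi_k\rho$ for large $k$. It is also invariant, hence contains $\rho$.

Suppose that $X_0\neq X_1$ both have holonomy $\rho$. Since $\hol$ is locally injective, there is a small sphere around $X_0$ that separates $X_0$ from $X_1$ and does not meet $\hol^{-1}(\rho)$. By Proposition~\ref{energy}(b) the minimum of $E_\rho$ on the sphere is greater than $v(S)$. Choose $E_1$ strictly between these two numbers and apply Proposition~\ref{push} to a path from $X_0$ to $X_1$. The resulting path has the same endpoints and lies in $\{E_\rho\leq E_1\}$. It therefore misses the sphere, which is impossible.
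\end{proof}

Theorem~\ref{rigid} is the combination of Theorem~\ref{unique} and Proposition~\ref{recur}.

\begin{proof}[Proof of Corollaries~\ref{chamber} and \ref{domain}]
As $\hol$ is continuous and open, Theorem~\ref{unique} shows that it restricts to an equivariant homeomorphism $\hol^{-1}(\cN(\bt))\to\cN(\bt)$. Hence $\Mod$ acts properly on $\cN(\bt)$. By Proposition~\ref{recur} it does not act properly on any invariant set containing a point outside $\cN(\bt)$. This proves Corollary~\ref{domain}.

Under condition (i) of Corollary~\ref{chamber} there are no light curves, so $\cN(\bt)=\cX(\bt)$ by Proposition~\ref{full}. This gives (iii), which implies (ii) and (iv). If (i) fails then Lemma~\ref{nonrigid} provides a cone metric with an elliptic curve, and Proposition~\ref{recur} shows that both (ii) and (iv) fail.
\end{proof}

\subsection{Local behaviour in a collar}\label{sec:collar}

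Here we prove Proposition~\ref{light}. The pair of pants cut off by a light curve has negative volume, so the harmonic map must reverse orientation somewhere in the collar. We show that under \eqref{KKT} this cannot happen if the holonomy of the curve fixes a point at infinity.

We first recall the differentials of length functions. Lift a curve $\beta$ to the imaginary axis of the upper half-plane. Let $\Theta_\beta$ be the sum of the translates of $(dz/z)^2$ over the cosets of the stabiliser of the axis. Gardiner's formula \cite{Gar} states that $d\ell_\beta(\mu)=\frac2\pi\re\int\Theta_\beta\,\mu$. For curves $\beta,\gamma$ that are disjoint or equal, the Petersson product $\langle\Theta_\beta,\Theta_\gamma\rangle$ is real by Wolpert's cosine formula \cite{Wol}, and Riera's formula \cite{Rie} gives
\begin{equation}\label{riera}
\langle\Theta_\beta,\Theta_\gamma\rangle\geq\tfrac\pi2\,\ell_\gamma\,\delta_{\beta\gamma}.
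\end{equation}

We also need the following pointwise bound, in the hyperbolic norm, for $\ell_\beta\leq1$:
\begin{equation}\label{thick}
|\Theta_\beta|\leq C(r)\,\ell_\beta^2\qquad\text{at points of injectivity radius at least }r.
\end{equation}
To see this, let $s$ be the distance to the core of the annular cover of $\beta$. There the norm of $(dz/z)^2$ is $\cosh^{-2}s$, and equidistant circles have length $\ell_\beta\cosh s$. The lifts of an embedded ball of radius $r$ are disjoint and lie in $\{s\geq s_0\}$, where $s_0=\log(1/\ell_\beta)-C'(r)$. On each lift $\cosh^{-2}s$ varies by a bounded factor. Hence the series is bounded by a multiple of $\int_{s_0}^\infty\ell_\beta\,ds/\cosh s$, which gives \eqref{thick}.

\begin{proof}[Proof of Proposition~\ref{light}]
Suppose that the statement is false. Then there are $(\rho_k,X_k)\in\cN(\bt)\times\cT$, of energy at most $E_0$, that satisfy \eqref{KKT} with coefficients not all zero and with light curves of length at most $1/k$. Pass to the situation of Lemma~\ref{limit}. We mostly drop the index $k$, and $C$ denotes constants independent of $k$. After multiplying the $\lambda_\beta$ by a positive constant, Proposition~\ref{energy}(a) and Gardiner's formula turn \eqref{KKT} into
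\[
q=-\sum_\beta\lambda_\beta\Theta_\beta .
\]
Let $\gamma$ be a curve for which $\lambda_\gamma\ell_\gamma^2$ is largest. Along a subsequence $\gamma$ is a fixed element of $\Gamma$.

\medskip
\noindent\textit{Step 1. The Hopf differential is almost a positive constant on the collar.}

On the annular cover of $\gamma$ use the flat coordinate $w=t+i\phi$, $\phi\in\br/2\pi\bz$, in which $\gamma=\{t=0\}$ and $(dz/z)^2=-(\ell_\gamma/2\pi)^2dw^2$. We identify $q$ with its coefficient in this coordinate. Let $c$ be the constant term of its Fourier series. The squared Petersson norm of $(dz/z)^2$ on the annulus is $\pi\ell_\gamma/2$, so unfolding gives $\langle q,\Theta_\gamma\rangle=-2\pi^3c/\ell_\gamma$. By \eqref{riera}, $c$ is real and
\[
c\geq\frac{\lambda_\gamma\ell_\gamma^2}{4\pi^2}>0.
\]
By \eqref{thick} and the choice of $\gamma$, the hyperbolic norm of $q$ is at most $C(r)c$ wherever the injectivity radius is at least $r$.

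Let $\{|t|\leq T\}$ be the embedded collar whose boundary circles have length $1$, so that $T\to\infty$. The injectivity radius is bounded below on its boundary, hence $|q|\leq Cc$ there. Estimating the Fourier coefficients on the two boundary circles gives $|q-c|\leq Cc\,e^{|t|-T}$ for $|t|\leq T-1$.

Fix a large constant $R\geq2$. We work on the cylinder $A=\{|t|\leq T-R\}$, and write $d(t)=T-R-|t|$ for the distance to $\partial A$. On $A$ we have $|q/c-1|\leq\frac12$. Thus $\log(q/c)$ is a single-valued holomorphic function, and
\begin{equation}\label{qest}
|\log(q/c)|+|\partial_w\log q|\leq Ce^{-d}.
\end{equation}
Since $2\int_A|q|\leq E_0$ and $T\to\infty$, we have $c\to0$. Consequently the limit maps of Lemma~\ref{limit} all have vanishing Hopf differential.

\medskip
\noindent\textit{Step 2. The orientations at the two ends are opposite.}

On one side of $\gamma$, say the side $t>0$, the component of $S\setminus\Gamma$ is a pair of pants $P$ with $v(P)<0$. Let $F$ be the component on the other side. Then $v(F)>0$. Indeed, if $\gamma$ is its only boundary curve then $v(F)=v(S)-v(P)$. Otherwise $|\chi(F)|$ is positive and at least the number of punctures in $F$.

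The limits $\sigma_F$ and $\sigma_P$ are full. By \eqref{translation} they send boundary curves to elements of translation length zero, and these elements are not elliptic because $\rho_k\in\cN(\bt)$. None of them is the identity. For $\sigma_F$ this follows from Lemma~\ref{fullhyp}(a). For $\sigma_P$ it holds because the two angles of $P$ do not sum to $2\pi$. So all of these elements are parabolic, and in particular $f_F$ and $f_P$ are not constant. By Lemma~\ref{conformal}(a), $f_F$ is holomorphic and $f_P$ is antiholomorphic.

The element $\rho_k(\gamma)$ is not elliptic, so we can conjugate it to the form $z\mapsto\kappa z+\kappa'$ with $\kappa>0$ and $\kappa'\in\br$. With this normalisation the functions $a$ and $b$ of \eqref{ab} are {\em single-valued} on the collar. They have no zeros on $A$ since $ab=q$. They are uniformly bounded on $A$ by the interior gradient estimate for harmonic maps \cite{Sch}, applied on flat unit disks. Define $u$ by
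\[
|a|=|q|^{1/2}e^{u},\qquad|b|=|q|^{1/2}e^{-u}.
\]

Near the left boundary circle of $A$, $|a|^2$ converges smoothly to the energy density of $f_F$, and $|b|\to0$. Near the right boundary circle, $|b|^2$ converges smoothly to the energy density of $f_P$. By Lemma~\ref{conformal}(b) we may take $R$ so large that both limits are positive, and that for large $k$
\begin{equation}\label{leftend}
\big|\partial_t\log|a|\big|+|a|+|b|<1\qquad\text{on the left boundary circle}.
\end{equation}
Together with \eqref{qest} and $c\to0$, this shows that $u_\phi$ is uniformly bounded on $\partial A$, and that
\begin{equation}\label{ends}
u\to+\infty\ \text{ on the left boundary circle},\qquad u\to-\infty\ \text{ on the right boundary circle}.
\end{equation}

\medskip
\noindent\textit{Step 3. The function $u$ is almost independent of $\phi$.}

The harmonic map equation is $f_{w\bar w}+if_wf_{\bar w}/\im f=0$. In terms of $a$ and $b$ it becomes
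\begin{equation}\label{first}
\partial_{\bar w}\log a=-\tfrac i2(\bar a+\bar b)=-\partial_{\bar w}\log b .
\end{equation}
Differentiating once more gives the Bochner identity $\Delta\log|a|=|a|^2-|b|^2$, where $\Delta=\partial_t^2+\partial_\phi^2$. Equivalently $\Delta u=2|q|\sinh2u$. Hence $U=u_\phi$ satisfies
\[
\Delta U=4|q|\cosh(2u)\,U+Q,\qquad Q=(|a|^2-|b|^2)\,\partial_\phi\log|q|,
\]
and $|Q|\leq Ce^{-d}$ by \eqref{qest}.

Put $N(t)=\int U^2d\phi$. Since $U$ has mean zero on each circle, $\int U_\phi^2\,d\phi\geq N$. Therefore
\[
N''\geq2\int UU_{tt}\,d\phi\geq2\int U_\phi^2\,d\phi+2\int UQ\,d\phi\geq N-Ce^{-2d}.
\]
Compare $N$ with $M(t)=B\big(e^{(t-T+R)/2}+e^{(-t-T+R)/2}\big)$, which satisfies $M''=M/4$. For a large constant $B$, independent of $k$, we have $M''\leq M-Ce^{-2d}$, and $M\geq N$ at both endpoints. The maximum principle gives $N\leq M\leq2Be^{-d/2}$. Writing $u_0(t)$ for the mean of $u$ over the circle at height $t$, we conclude that
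\begin{equation}\label{osc}
|u-u_0|\leq Ce^{-d/4}\qquad\text{on }A.
\end{equation}

\medskip
\noindent\textit{Step 4. The mean $u_0$ cannot change sign.}

Write $a=|a|e^{i\psi}$. The real part of \eqref{first} is
\begin{equation}\label{real}
\partial_t\log|a|-\partial_\phi\psi=-\im(a+b).
\end{equation}
The mean of $\partial_\phi\psi$ over a circle is the winding number of $a$. It is an integer independent of $t$, because $a$ is single-valued and has no zeros. By \eqref{leftend} and \eqref{real} this integer is zero. Also, the mean of $\log|q|$ is independent of $t$, since $\log q$ is single-valued and holomorphic. Hence $u_0'$ is the mean of $-\im(a+b)$.

Now
\[
\im(a+b)=|q|^{1/2}\big(e^u\sin\psi-e^{-u}\sin(\psi-\arg q)\big),
\]
so that $|\im(a+b)|\leq|q|^{1/2}(2|\sinh u|+e^{-u}|\arg q|)$. Using \eqref{qest} and \eqref{osc} we obtain a constant $C_1$, independent of $k$, with
\begin{equation}\label{gronwall}
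|u_0'|\leq C_1\sqrt c\,\big(|u_0|+e^{-d/4}\big)\qquad\text{wherever }|u_0|\leq1.
\end{equation}

By \eqref{ends} there is $t_0$ with $u_0(t_0)=0$. Move $t$ from $t_0$ towards the {\em nearer} end of $A$. For $s$ between $t_0$ and $t$ we then have $d(s)\geq|s-t|$. Take $k$ so large that $C_1\sqrt c<\frac1{16}$. As long as $|u_0|\leq1$, Gr\"onwall's inequality and \eqref{gronwall} give
\[
|u_0(t)|\leq C_1\sqrt c\int_0^\infty e^{(C_1\sqrt c-1/4)x}\,dx<\tfrac13 .
\]
So $|u_0|<\frac13$ all the way to that end of $A$, which contradicts \eqref{ends}.
\end{proof}

\begin{remark}
The sinh-Gordon equation of Step 3 does have solutions that change sign across a long cylinder. They are excluded by the first order equation \eqref{real} together with the positivity of $c$. When $\rho(\gamma)$ is elliptic, there is no invariant point at infinity and the function $a$ is not defined on the collar. This is consistent with Proposition~\ref{recur}.
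\end{remark}

\appendix

\section{Equivariant harmonic maps}\label{harmonic}

In this appendix we prove Lemmas~\ref{limit} and \ref{conformal} and Proposition~\ref{energy}. The arguments are the usual ones for closed surfaces \cite{GWe,Trb}, with a modification at the punctures. We quote two facts about maps to $\bh$.
\begin{itemize}
\item If a representation fixes no point at infinity and admits an equivariant map of finite energy, then it admits an energy minimising equivariant map, and this map is smooth and harmonic \cite{Cor,KSc}.
\item On compact subsets of the domain, all derivatives of a harmonic map are bounded in terms of its energy \cite{Sch}.
\end{itemize}

Let $\rho\in\cX(\bt)$. It fixes no point at infinity, since $\rho(c_1)$ is elliptic. Call an equivariant map {\em capped} if near each puncture it is constant, with value the centre of the corresponding rotation. Capped maps exist and have finite energy, so a minimiser exists.

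Any map $f$ of finite energy can be capped at small cost. Write an end as $\{t>0\}\times\br/2\pi\bz$ and choose $t_m\to\infty$ with $\int_{t=t_m}|f_\phi|^2d\phi\to0$. The image of the circle $t=t_m$ is a path of length $o(1)$ from a point to its image under a rotation through $\theta_j\in(0,2\pi)$. It therefore lies within distance $o(1)$ of the centre. Replace $f$ on $t_m\leq t\leq t_m+1$ by the geodesic contraction to the centre, and by the constant map beyond. This changes both the energy and the integral of the Jacobian by $o(1)$. Thus $E_\rho(X)$ is the infimum over capped maps, and every $f$ of finite energy satisfies
\begin{equation}\label{jac}
\int_S(|a|^2-|b|^2)\,dt\,d\phi=\Vol(\rho)=v(S).
\end{equation}

Energy is convex along geodesic homotopies, and in negative curvature two distinct minimisers must have rank at most one everywhere. By \eqref{jac} the minimiser is therefore unique. Its Hopf differential is holomorphic because the map is harmonic, and $2|q|\leq|a|^2+|b|^2$.

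\begin{proof}[Proof of Lemma~\ref{limit}]
Part (a) is the compactness of the moduli space of nodal hyperbolic surfaces \cite{Ber}. Given $F$, compose $f_k$ with an isometry so that a lift of a base point of $F$ is sent to a fixed point of $\bh$. By the derivative bounds, a subsequence converges smoothly on compact sets. The same bounds show that the images of the generators of $\pi_1(F)$ move this point a bounded distance, so the representations subconverge too. If all lengths are at least $\epsilon$ then $\Gamma$ is empty, which gives the last statement.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{conformal}]
The functions $a$ and $b$ are real analytic and $ab=0$, so $f$ is holomorphic or antiholomorphic. Suppose first that it is holomorphic.

Near $p_j$, use a coordinate $z$ and the disk model centred at the fixed point of $\sigma(c_j)$. Then $f=z^{\theta_j/2\pi}h(z)$ with $h$ single-valued. Since $|f|<1$ and $\theta_j<2\pi$, the function $h$ extends holomorphically over $0$.

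Near a boundary curve, normalise the holonomy to be translation by $\pm2\pi$. Then $e^{if}$ is a bounded nowhere vanishing holomorphic function of $z=e^{-w}$ on a punctured disk, with winding number $\pm1$. It must extend with a simple zero. So $f=iw+h(e^{-w})$ with $h$ holomorphic at $0$, which gives (b).

It follows that the pullback metric has cusps at the boundary curves, cone angles in $\theta_j+2\pi\bz_{\geq0}$ at the $p_j$, and finitely many branch points. By the Gauss--Bonnet formula its area is
\[
0<\Vol(\sigma)=v(F)-2\pi m,
\]
where $m\geq0$ is the total branching order, including that at the $p_j$.

If $f$ is antiholomorphic, compose it with a reflection of $\bh$. This replaces $\theta_j$ by $2\pi-\theta_j$ and changes the sign of the volume, so (b) holds and $\Vol(\sigma)<0$. This proves (a). In the situation of (c), $f$ is holomorphic and $m=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{energy}]
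It remains to prove (a) and (b). Parametrise a neighbourhood of $X$ in $\cT$ by a finite dimensional space of smooth Beltrami differentials supported in a fixed compact subset of $S$. Let $(\rho_k,X_k)\to(\rho,X)$, with representatives chosen so that $\rho_k\to\rho$.

A capped map for $\rho$ is a section of a flat $\bh$-bundle. Choose smooth identifications of the bundles for $\rho_k$ with the bundle for $\rho$, under which the flat connections converge and the constant sections near the punctures correspond. This turns the map into capped maps for $\rho_k$ with converging energies. Hence $\limsup E_{\rho_k}(X_k)\leq E_\rho(X)$.

The minimisers $f_k$ therefore have locally bounded derivatives. The image of a base point is moved a bounded distance by the rotation $\rho_k(c_1)$, so it stays in a compact set. Any subsequential limit of $f_k$ is $\rho$-equivariant, with energy at most the lower limit of the energies, so it is the minimiser $f$. Thus $E_{\rho_k}(X_k)\to E_\rho(X)$, and $f_k\to f$ smoothly on compact sets.

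For a fixed map, changing the conformal structure by $\mu$ changes the energy by $-4\re\int q\mu+O(\|\mu\|_\infty^2)$, with constant controlled by the energy. Apply this to the minimiser at $X$ for an upper bound, and to the minimiser at $\mu$ for a lower bound. As the latter converges to the former on the support of $\mu$, we find that $E_\rho$ is differentiable, with the stated derivative. The convergence $f_k\to f$ shows that the derivative is continuous in $(\rho,X)$. This proves (a).

By \eqref{jac}, $E_\rho(X)=v(S)+2\int|b|^2\geq v(S)$, and equality forces $q=0$. Since $q$ is holomorphic and integrable, $q=0$ is equivalent to $dE_\rho(X)=0$. If $q=0$ then $\hol(X)=\rho$ by Lemma~\ref{conformal}(c). Finally, if $\hol(X)=\rho$ then the developing map has energy $v(S)$. This proves (b).
\end{proof}

\section{Rigid and non-rigid surfaces}\label{examples}

In this appendix we construct surfaces of both kinds in Theorem~\ref{rigid}. The first construction is needed for Corollary~\ref{chamber}.

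\begin{lemma}\label{nonrigid}
If $\theta_1+\theta_2>2\pi$ then some metric in $\cT(\bt)$ has a curve with elliptic holonomy.
\end{lemma}

\begin{proof}
Put $\theta_*=\theta_1+\theta_2-2\pi\in(0,2\pi)$. For $0<\theta\leq\theta_*$ the angles $(\theta,\theta_3,\dots,\theta_n)$ have Gauss--Bonnet area $v(S)+\theta_*-\theta>0$. So they are realised by cone metrics $Y_\theta$ in a fixed conformal class, depending continuously on $\theta$.

For $\theta<\theta_*$ there is a hyperbolic triangle $OP_1P_2$ with angles $\theta/2$, $\pi-\theta_1/2$ and $\pi-\theta_2/2$. Its area is $(\theta_*-\theta)/2$, and its diameter tends to zero as $\theta\to\theta_*$. For $\theta$ close to $\theta_*$, two copies of the triangle glued along $OP_1$ and $OP_2$ embed in $Y_\theta$ as a neighbourhood of the cone point of angle $\theta$.

Remove this neighbourhood and glue together the two exposed copies of $P_1P_2$. The result has cone angles $\theta_1$ and $\theta_2$ at $P_1$ and $P_2$, so it gives a point of $\cT(\bt)$. The loop around $P_1P_2$ has holonomy a rotation through $\theta$. It is not peripheral, because $(g,n)=(0,3)$ would require $\theta_1+\theta_2+\theta_3<2\pi$.
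\end{proof}

\begin{lemma}
If $g\geq1$ and $n\geq2$ then for every $\bt$ some metric in $\cT(\bt)$ has no curve with elliptic holonomy.
\end{lemma}

\begin{proof}
For $\ell>0$, four copies of a quadrilateral with three right angles and fourth angle $\theta_j/4$ glue to an annulus with two geodesic boundaries of length $\ell$ and one cone point of angle $\theta_j$. By \cite[Theorem 2.3.1]{Bus}, the perpendiculars from the cone point to the two boundaries have length $d_j$, where
\[
\sinh d_j=\coth(\ell/2)\cot(\theta_j/4).
\]
Glue the $n$ annuli in a ring. If $g>1$, include in the ring a smooth hyperbolic surface of genus $g-1$ with two geodesic boundaries of length $\ell$. We take $\ell$ small, so that all $d_j$ are large.

Consider an embedded arc from $p_j$ to $p_k$, $j\neq k$, that meets the gluing curves minimally, and develop the surface along it. At each crossing the arc enters a half-plane bounded by the developed gluing curve. Call these half-planes $H_1,\dots,H_m$. We claim that $H_{i+1}\subset H_i$. This says that the two half-planes facing away from the piece between the two crossings are disjoint.

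In the smooth piece this holds for every essential arc. In an annulus, up to sliding its endpoints, an essential embedded arc either is the common perpendicular of the two boundaries, or runs from one boundary once around the cone point and back. In the first case the half-planes are clearly disjoint. In the second case they lie at a large distance from the developed cone point and differ by a rotation about it through the cone angle. They are then disjoint once $\ell$ is small enough, depending only on $\bt$. This proves the claim.

The first and last segments of the arc are isotopic to perpendiculars. So the developed image of $p_j$ lies outside $H_1$ at distance $d_j$, while that of $p_k$ lies in $H_m\subset H_1$. Hence $D\geq d_j$ in \eqref{trace}, and for small $\ell$ every light curve has hyperbolic holonomy. The lemma now follows from Proposition~\ref{full}.
\end{proof}

\end{document}
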